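\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The tight reverse Minkowski inequality for Eisenstein lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regev and Stephens-Davidowitz asked whether $\ZZ^n$ has the largest Gaussian mass among the lattices of rank $n$ with no sublattice of covolume less than one. We prove this inequality, in every rank and at every scale, for lattices with a fixed-point-free automorphism of order three. For these lattices we also show that the sum of $n/2$ hexagonal lattices is extremal up to a factor $1.0004^{n/2}$. The proof constructs a function on an elliptic curve whose Laplacian is controlled by Riemann's theta relation.
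\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a lattice of rank $n$ in a Euclidean space. Its Gaussian mass is the theta series
$$
\Theta_L(t)=\sum_{x\in L}e^{-\pi t|x|^2},\qquad t>0.
$$
The lattice is called \emph{weakly stable} if every non-zero sublattice has covolume at least $1$ in its span. It is called \emph{stable} if, in addition, its own covolume is $1$. For example, every integral lattice is weakly stable. The reverse Minkowski theorem, conjectured by Dadush and proved by Regev and Stephens-Davidowitz \cite{RS24}, says that $\Theta_L(t)\le 3/2$ for weakly stable $L$ and $t\ge 100(\log n+2)^2$. The same paper asks whether the \emph{tight reverse Minkowski inequality}
\begin{equation}\label{tight}
\Theta_L(t)\le \Theta_{\ZZ^n}(t)
\end{equation}
holds for all weakly stable $L$ and all $t>0$ (see also \cite{ERS, Re}).

The inequality \eqref{tight} was proved in \cite{RS24} for $t\ge (n+2)/(2\pi)$ and in the dual range of small $t$. Its analogue for the Epstein zeta function was proved in \cite{ERS}. Both arguments show that the function in question has no local maximum. They cannot give \eqref{tight} at all scales, because the Gaussian mass has local maxima in rank $32$ (see \cite{HMTVZ}). Kominers \cite{K3} showed that scalar Poisson certificates cannot give it for $n\ge 8$ either. Another approach to the reverse Minkowski theorem, by log-concave measures, is developed in \cite{LRR}.

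At all scales, \eqref{tight} is known for some classes of integral unimodular lattices: those of rank at most $32$ and the even ones of rank $40$ (see \cite{K1}), those obtained from binary self-dual codes (see \cite{K2}), and the extremal ones (see \cite{SDS}). Each of these classes is finite in a given rank.

In this paper we prove \eqref{tight} in \textbf{all ranks} and at \textbf{all scales} for the lattices which have an automorphism of order three without non-zero fixed vectors (see Theorem \ref{main} in \S\ref{sec:main}). These are the lattices over the Eisenstein integers. No integrality is assumed, and their similarity classes depend on $n^2/4-1$ real parameters. We obtain the stronger estimate
$$
\Theta_L(t)\le\bigl(1+6.015\,e^{-2\pi t/\sqrt3}\bigr)^{n/2},\qquad t\ge1,
$$
in which the exponent is optimal and $6.015$ cannot be replaced by a number less than $6$. We do not prove \eqref{tight} for arbitrary lattices.

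As in \cite{SW} and \cite{RS24}, we study a lattice which is extremal in the compact set of stable lattices. The new step is a lower bound for the second moment of its discrete Gaussian (Proposition \ref{moment}). In \S\ref{sec:theta} we couple the lattice with its dual by a parameter $\eps$ on an elliptic curve. In \S\ref{sec:flow} we attach a variational problem to the resulting theta series and show that the second moment bounds the Laplacian in $\eps$ of its value. This step resembles Kiselman's minimum principle \cite{Ki}. Its inputs are Riemann's theta relation and a covariance inequality from \cite{RS17}. In \S\ref{sec:proof} we show that the value develops a logarithmic pole at $\eps=0$, and we conclude as one does when bounding the multiplicity of a divisor by its degree. Some applications are given in \S\ref{sec:appl}.

\section{Eisenstein lattices and the main theorem}\label{sec:main}

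Let $\omega=e^{2\pi i/3}$ and $\cO=\ZZ[\omega]$. We put
$$
a=2/\sqrt3,
$$
so that $\CC/\cO$ has area $1/a$. We equip $\CC^m$ with the Euclidean product $\re(y^*x)$. An \emph{Eisenstein lattice} of rank $m$ is a full lattice $L\subset\CC^m$ with $\omega L=L$. Its rank over $\ZZ$ is $n=2m$. If a Euclidean lattice has an automorphism $\sigma$ of order three without non-zero fixed vectors, then $(2\sigma+1)/\sqrt3$ is an orthogonal complex structure, which makes it an Eisenstein lattice.

We call $L$ \emph{weakly $\cO$-stable} if $\vol(M)\ge1$ for every non-zero $\cO$-submodule $M\subset L$, where $\vol$ denotes the covolume in the span. We call it \emph{$\cO$-stable} if also $\vol(L)=1$. A weakly stable Eisenstein lattice is weakly $\cO$-stable. The only $\cO$-stable lattice of rank $1$, up to rotation, is the hexagonal lattice $H=\sqrt a\,\cO$. It has six vectors of norm $a$.

For $1\le b\le a$ we define
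\begin{equation}\label{beta}
\beta_b(t)=1+\frac{e^{-\pi b(t-1)}}{2\pi b-1}\quad(t\ge1),\qquad
\beta_b(t)=t^{-1}\beta_b(1/t)\quad(0<t\le1).
\end{equation}
For $t\ge1$ we have $\beta_a(t)=1+ce^{-\pi at}$, where $c=e^{\pi a}/(2\pi a-1)=6.014\ldots$

\begin{theorem}\label{main}
Let $L$ be a weakly $\cO$-stable Eisenstein lattice of rank $m\ge1$. Then for all $t>0$
\begin{equation}\label{mainbound}
\Theta_L(t)\le\beta_a(t)^m .
\end{equation}
In particular,
\begin{equation}\label{consequences}
\Theta_L(t)<\Theta_{\ZZ^{2m}}(t)\qquad\text{and}\qquad
\Theta_L(t)\le 1.0004^m\,\Theta_{H^m}(t).
\end{equation}
\end{theorem}

Let us check that \eqref{mainbound} implies \eqref{consequences}. The functions $\beta_a$, $\Theta_{\ZZ^2}$ and $\Theta_H$ satisfy the same functional equation, so we may assume that $t\ge1$. Then
$$
\beta_a(t)-1\le 0.16\,e^{-\pi(t-1)}<4e^{-\pi t}<\Theta_{\ZZ^2}(t)-1,
$$
and $\beta_a(t)-\Theta_H(t)\le(c-6)e^{-\pi a}<0.0004$.

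We say that a positive function $\chi$ on $(0,\infty)$ is \emph{geometrically convex} if $\log\chi(e^x)$ is convex in $x$.

\begin{lemma}\label{betalemma}
The function $\beta_b$ is continuously differentiable, decreasing and geometrically convex.
\end{lemma}

\begin{proof}
Put $h(t)=-t\beta_b'(t)/\beta_b(t)$. For $t\ge1$ we have
$$
h(t)=\pi bt\bigl(1-1/\beta_b(t)\bigr),\qquad h(1)=\tfrac12,\qquad
(\log h)'=1/t-\pi b/\beta_b<0 .
$$
For $t\le1$ we have $h(t)=1-h(1/t)$. Thus $h$ is continuous, positive and decreasing.
\end{proof}

\section{Stability and theta series}\label{sec:stab}

We recall some facts from reduction theory (see \cite{St, Gr}). The \emph{slope} of an Eisenstein lattice $M$ of rank $k$ is $\mu(M)=\vol(M)^{1/k}$. Every Eisenstein lattice has a unique filtration
$$
0=L_0\subset L_1\subset\dots\subset L_r=L
$$
by primitive submodules such that the quotients $L_j/L_{j-1}$ are similar to $\cO$-stable lattices and have strictly increasing slopes. Here quotients carry the metric given by orthogonal projection. This is the \emph{canonical filtration}.

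The Euclidean dual $L^\vee$ of an $\cO$-stable lattice of rank $m$ is $\cO$-stable, and Poisson summation gives
\begin{equation}\label{duality}
\Theta_L(t)=t^{-m}\Theta_{L^\vee}(1/t).
\end{equation}
A non-zero vector $x$ of such a lattice satisfies $|x|^2=a\vol(\cO x)\ge a$. By Mahler's criterion, the $\cO$-stable lattices of given rank form a compact set.

Let $\cP$ be the cone of positive definite Hermitian matrices, of size equal to the rank of the lattice under consideration. For $Q\in\cP$ we put
$$
\Theta_L(Q)=\sum_{x\in L}e^{-\pi x^*Qx}.
$$
Functions of Hermitian matrices are defined by the spectral theorem.

\begin{lemma}\label{shape}
Let $\chi$ be geometrically convex. Assume that $\Theta_M(t)\le\chi(t)^k$ for all $\cO$-stable lattices $M$ of rank $k\le m$ and all $t>0$. Let $L$ have rank $l\le m$.
\begin{enumerate}
\item If $L$ is $\cO$-stable, then $\Theta_L(Q)\le\det\chi(Q)$ for all $Q\in\cP$.
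\item If $L$ is weakly $\cO$-stable and $\chi$ is decreasing, then $\Theta_L(t)\le\chi(t)^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_1\le\dots\le\mu_l$ be the slopes of the quotients in the canonical filtration of $Q^{1/2}L$, each repeated according to its rank. By Poisson summation, the Gaussian mass of a translate of a lattice is at most that of the lattice. Hence $\Theta_L(Q)$ is at most the product of the masses of the quotients, and
$$
\Theta_L(Q)\le\chi(\mu_1)\cdots\chi(\mu_l).
$$
In case (2) we take $Q=tI$. Then $\mu_i\ge t$ for all $i$, which proves the claim.

In case (1), let $q_1\le\dots\le q_l$ be the eigenvalues of $Q$. A submodule $M\subset L$ of rank $k$ satisfies $\vol(Q^{1/2}M)\ge q_1\cdots q_k$. Therefore
$$
\log\mu_1+\dots+\log\mu_k\ge\log q_1+\dots+\log q_k
$$
whenever $k$ is the rank of a member of the filtration, with equality for $k=l$. Between two such ranks the left side is affine in $k$ and the right side is convex, so the inequality holds for all $k$. Karamata's inequality gives $\prod\chi(\mu_i)\le\prod\chi(q_i)$.
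\end{proof}

We also need a rough bound, with a constant which depends on the rank.

\begin{lemma}\label{rough}
For every $m$ there is a constant $c_0>0$ such that
$$
\chi_0(t)=1+c_0t^{-1/2}+t^{-1}
$$
satisfies the assumptions of Lemma \ref{shape}.
\end{lemma}

\begin{proof}
A sum of powers is geometrically convex. An $\cO$-stable lattice $M$ of rank at most $m$ has at most $(2R+1)^{2m}$ vectors of length at most $R$. Thus $\Theta_M(1)\le c_0$ for some $c_0=c_0(m)$. For $t\ge1$ we get $\Theta_M(t)-1\le c_0e^{-\pi(t-1)}\le c_0t^{-1/2}$. The case $t\le1$ follows from \eqref{duality}.
\end{proof}

\section{A theta series for a lattice and its dual}\label{sec:theta}

It was shown in \cite{RS17} that the fourth cumulant of a centred discrete Gaussian is non-negative. We need the following more precise consequence of Riemann's relation.

\begin{lemma}\label{fourth}
Let $\Lambda\subset\RR^d$ be a full lattice and $\vartheta(z)=\sum_{x\in\Lambda}e^{-\pi|x|^2+(z,x)}$, $z\in\RR^d$. The term of degree four in the Taylor expansion of $\log\vartheta$ at $0$ is a finite sum of fourth powers of real linear forms.
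\end{lemma}

\begin{proof}
Let $p$ and $q$ run over representatives of $\Lambda/2\Lambda$ and $\Lambda^\vee/2\Lambda^\vee$. The real functions
$$
\vartheta_{p,q}(z)=\sum_{x\in\Lambda}(-1)^{(q,x)}e^{-\pi|x+p/2|^2+(z,x+p/2)}
$$
satisfy $\vartheta_{p,q}(-z)=(-1)^{(p,q)}\vartheta_{p,q}(z)$. Riemann's relation (see \cite[Chapter II, \S6]{Mu}) states that
$$
2^{-d}\sum_{p,q}\prod_{j=1}^4\vartheta_{p,q}(z_j)=\prod\vartheta\Bigl(\frac{z_1\pm z_2\pm z_3\pm z_4}2\Bigr),
$$
where the last product is over the four choices with an even number of minus signs. We subtract the relation for $(z,z,z,-z)$ from the relation for $(z,z,z,z)$ and obtain
$$
\vartheta(2z)\vartheta(0)^3-\vartheta(z)^4=2^{1-d}\sum_{(p,q)\ \mathrm{odd}}\vartheta_{p,q}(z)^4 .
$$
Let $P_4$ be the term of degree four of the even function $\log\vartheta$. The left side equals $12\,\vartheta(0)^4P_4(z)+O(|z|^6)$. The functions on the right side are odd, so its term of degree four is a sum of fourth powers.
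\end{proof}

From now until the end of the proof of Proposition \ref{moment}, we fix an $\cO$-stable lattice $L$ of rank $m$ and a number $t>0$. We put
$$
C_0=\frac{\pi}{\Theta_L(t)}\sum_{x\in L}xx^*e^{-\pi t|x|^2},\qquad\text{so that}\quad
\tr C_0=-\frac{\Theta_L'(t)}{\Theta_L(t)}.
$$
For $S\in\cP$, $\eps\in\CC$ and $w=\binom uv\in\CC^m\oplus\CC^m$ we define
\begin{multline*}
\cZ(S,\eps;w)=\frac1{\Theta_L(t)}\sum_{x\in L,\ y\in L^\vee}
\exp\Bigl(-\pi t|x|^2-\pi y^*Sy+2\pi i\re(\eps y^*x)\\
+2\sqrt\pi\re(u^*x)+2\sqrt\pi\, i\re(v^*y)\Bigr).
\end{multline*}
This function is $\cO$-periodic in $\eps$, and it is invariant under $w\mapsto-w$ and $w\mapsto\omega w$. Write $S^{-1}[z]=z^*S^{-1}z$. Poisson summation in $y$, and then separately in $x$, gives the two formulas
\begin{align}
\cZ&=\frac1{\Theta_L(t)\det S}\sum_{x,x'\in L}
e^{-\pi t|x|^2-\pi S^{-1}[x'+\eps x+v/\sqrt\pi]+2\sqrt\pi\re(u^*x)},\label{P1}\\
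\cZ&=\frac{e^{|u|^2/t}}{t^m\Theta_L(t)}\sum_{y\in L^\vee}\ \sum_{k\in L^\vee+\bar\eps y}
e^{-\pi|k|^2/t-\pi y^*Sy+2\sqrt\pi\, i\re(u^*k/t+v^*y)}.\label{P2}
\end{align}

By \eqref{P1}, $\cZ$ is positive. Up to a factor $\mathrm{const}\cdot e^{-S^{-1}[v]}$ and a real linear change of variables, it is the function $\vartheta$ of Lemma \ref{fourth} for a Euclidean structure on $L\oplus L$. The invariance under $\omega$ forces the quadratic term of $\log\cZ$ to be Hermitian. Hence
\begin{equation}\label{taylor}
\log\cZ=F+w^*\cC w+\frac1{24}\sum_g(w^*g+g^*w)^4+O(|w|^6),\qquad
\cC=\begin{pmatrix}A&G\\G^*&-B\end{pmatrix}.
\end{equation}
The real number $F$ and the Hermitian matrix $\cC$ are smooth functions of $(S,\eps)$. The vector $g=\binom{g_1}{g_2}\in\CC^m\oplus\CC^m$ runs over a finite family which depends on $(S,\eps)$.

\begin{lemma}\label{heat}
Put $\cM=\left(\begin{smallmatrix}0&\bar\eps I\\ \eps I&S\end{smallmatrix}\right)$. The differentials with respect to $(S,\eps)$ satisfy
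$$
dF=\tr(\cC\,d\cM),\qquad
d\cC=\cC\,d\cM\,\cC+\sum_g(g^*d\cM\,g)\,gg^* .
$$
\end{lemma}

\begin{proof}
Let $\partial_j=\partial/\partial w_j$ and $\ell=\log\cZ$. Termwise differentiation gives the heat equation $d\cZ=\sum d\cM_{jk}\,\partial_j\bar\partial_k\cZ$, that is,
$$
d\ell=\sum_{j,k}d\cM_{jk}\,(\partial_j\bar\partial_k\ell+\partial_j\ell\,\bar\partial_k\ell).
$$
We evaluate this identity and its derivatives $\bar\partial_p\partial_q$ at $w=0$ by means of \eqref{taylor}.
\end{proof}

We use the following result of Regev and Stephens-Davidowitz.

\begin{proposition}[Corollary 3.2 in \cite{RS17}]\label{cov}
Let $\Lambda\subset\RR^d$ be a full lattice and $z\in\RR^d$. Let $V(z)$ be the covariance matrix of the probability measure on $\Lambda+z$ proportional to $e^{-\pi|x|^2}$. Then $V(z)-V(0)$ is positive semidefinite.
\end{proposition}

\begin{lemma}\label{signs}
We have $A\succeq0$ and $\cC\preceq\left(\begin{smallmatrix}C_0&0\\0&0\end{smallmatrix}\right)$. In particular, $B\succeq0$.
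\end{lemma}

\begin{proof}
By \eqref{P1} with $v=0$, the matrix $A$ is the mean of $\pi xx^*$ for a probability measure. By \eqref{P2},
$$
w^*\cC w=|u|^2/t-2\pi\Var\bigl(\re(u^*k/t+v^*y)\bigr),
$$
where the pair $(k,y)$ has probability proportional to $e^{-\pi|k|^2/t-\pi y^*Sy}$. The variance is at least the mean of the conditional variances given $y$. By Proposition \ref{cov}, each of them is at least the conditional variance for $y=0$. The part $y=0$ of $\cZ$ is $\Theta_L(t)^{-1}\sum_x e^{-\pi t|x|^2+2\sqrt\pi\re(u^*x)}$, and the quadratic term of its logarithm is $u^*C_0u$. Thus $w^*\cC w\le u^*C_0u$.
\end{proof}

\section{A Hamiltonian system on the positive cone}\label{sec:flow}

For $N\ge0$ and $\eps\in\CC$, a \emph{trajectory} is a solution $(S,W):[0,N]\to\cP\times\cP$ of
\begin{equation}\label{system}
\dot S=W^{-1},\qquad \dot W=-B(S,\eps),\qquad W(N)=I .
\end{equation}
We denote the time variable by $s$. Since $B\succeq0$, every trajectory satisfies
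\begin{equation}\label{apriori}
W\succeq I,\qquad 0\prec\dot S\preceq I .
\end{equation}

We linearise this system along a trajectory. Let $e\in\{0,1\}$ and let $\Sigma(s)$, $\Omega(s)$ be complex $m\times m$ matrices. We put
$$
J=\begin{pmatrix}0\\I\end{pmatrix},\qquad K=\begin{pmatrix}eI&\Sigma\end{pmatrix},\qquad
D=\cC JK\cC+\sum_g(g_2^*Kg)\,gg^* .
$$
By Lemma \ref{heat}, $D$ is the variation of $\cC$ corresponding to the complex variation $JK$ of $\cM$. We denote its $m\times m$ blocks by $D_{jk}$. The linearised system is
\begin{equation}\label{linear}
\dot\Sigma=-W^{-1}\Omega W^{-1},\qquad\dot\Omega=D_{22}.
\end{equation}
The case $e=0$ describes variations with fixed $\eps$. The case $e=1$ describes the derivative $\partial/\partial\eps$ of a family of trajectories.

\begin{lemma}\label{key}
Let $(\Sigma,\Omega)$ solve \eqref{linear} with $\Sigma(0)=0$ and $\Omega(N)=0$. Put $\Gamma=K\cC J$. Then
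$$
e\int_0^N\tr D_{21}\,ds+\int_0^N\bigl\|W^{1/2}(\Gamma+\dot\Sigma W)W^{-1/2}\bigr\|^2ds\le e\tr C_0,
$$
where $\|\cdot\|$ is the Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
Put $P=K\cC K^*$. We have $\dot K=\dot\Sigma J^*$, and Lemma \ref{heat} gives
$$
\dot\cC=\cC JW^{-1}J^*\cC+\sum_g(g_2^*W^{-1}g_2)\,gg^* .
$$
Therefore
\begin{multline*}
\frac d{ds}\tr(WP)=-\tr(BP)+2\re\tr(W\dot\Sigma\Gamma^*)+\tr(W\Gamma W^{-1}\Gamma^*)\\
+\sum_g|W^{-1/2}g_2|^2\,|W^{1/2}Kg|^2 .
\end{multline*}
On the other hand, $\Omega=-W\dot\Sigma W$ and $J^*\cC J=-B$, so
\begin{align*}
\frac d{ds}\tr(\Sigma^*\Omega)+e\tr D_{21}
&=-\tr(\dot\Sigma^*W\dot\Sigma W)+\tr(J^*DK^*)\\
&=-\tr(\dot\Sigma^*W\dot\Sigma W)-\tr(BP)+\sum_g|g_2^*Kg|^2 .
\end{align*}
We subtract the two identities. For $\Phi=\tr(WP)-\tr(\Sigma^*\Omega)$ this gives
\begin{multline*}
\dot\Phi-e\tr D_{21}=\bigl\|W^{1/2}(\Gamma+\dot\Sigma W)W^{-1/2}\bigr\|^2\\
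+\sum_g\Bigl(|W^{-1/2}g_2|^2\,|W^{1/2}Kg|^2-|g_2^*Kg|^2\Bigr).
\end{multline*}
The last sum is non-negative by the Cauchy--Schwarz inequality. By Lemma \ref{signs} and the boundary conditions,
$$
\Phi(0)=e\tr(WA)|_{s=0}\ge0,\qquad \Phi(N)=\tr(K\cC K^*)|_{s=N}\le e\tr C_0 .
$$
It remains to integrate over $[0,N]$.
\end{proof}

\begin{proposition}\label{unique}
For all $N\ge0$, $S_0\in\cP$ and $\eps\in\CC$ there is exactly one trajectory with $S(0)=S_0$. It depends smoothly on $(N,S_0,\eps)$.
\end{proposition}

\begin{proof}
We fix $\eps$. A trajectory is determined by the pair $(N,S(N))$, and the pairs which occur form an open subset $\mathcal D$ of $[0,\infty)\times\cP$. Consider the map
$$
\Pi:\mathcal D\to[0,\infty)\times\cP,\qquad (N,S(N))\mapsto(N,S(0)).
$$
A vector in the kernel of its differential gives a solution of \eqref{linear} with $e=0$, $\Sigma(0)=0$ and $\Omega(N)=0$. In this case $\Gamma=-\Sigma B$, and Lemma \ref{key} yields $\dot\Sigma=\Sigma BW^{-1}$. Hence $\Sigma$ vanishes identically. Thus $\Pi$ is a local diffeomorphism.

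Suppose that $(N,S(0))$ stays in a compact set. By \eqref{apriori}, $S$ stays in a compact subset of $\cP$. The matrix $B$ is bounded there, so $W$ also stays in a compact subset of $\cP$. It follows that $\Pi$ is proper. A proper local diffeomorphism with connected target is a covering. Since $\Pi$ has one sheet over $N=0$, it is bijective. The smooth dependence, including that on $\eps$, follows from the implicit function theorem.
\end{proof}

The \emph{action} of a continuously differentiable path $S:[0,N]\to\cP$ with $\dot S\succ0$ is
\begin{equation}\label{action}
\int_0^N\bigl(F(S,\eps)+\log\det\dot S+m\bigr)\,ds-\tr S(N).
\end{equation}
Let $U(N,S_0,\eps)$ be the action of the trajectory with $S(0)=S_0$. This function is smooth and $\cO$-periodic in $\eps$.

\begin{proposition}\label{value}
The action of every path with $S(0)=S_0$ is at most $U(N,S_0,\eps)$. Moreover,
\begin{equation}\label{laplace}
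\frac{\partial^2U}{\partial\eps\,\partial\bar\eps}\le\tr C_0 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{heat}, $dF=-\tr(B\,dS)+\tr G\,d\eps+\tr G^*d\bar\eps$. We vary \eqref{action} and integrate by parts using \eqref{system}. This gives
$$
\nabla_{S_0}U=-W(0),\qquad\frac{\partial U}{\partial\bar\eps}=\int_0^N\tr G^*\,ds .
$$
Now apply $\partial/\partial\eps$ to the second formula. The matrices $\Sigma=\partial S/\partial\eps$ and $\Omega=\partial W/\partial\eps$ satisfy the assumptions of Lemma \ref{key} with $e=1$, and the derivative of $G^*$ is $D_{21}$. This proves \eqref{laplace}.

A final segment of a trajectory is again a trajectory. Differentiating $U(N-s,S(s),\eps)$ along a trajectory, we therefore obtain
$$
\partial U/\partial N=F-\log\det W,\qquad\text{where }W=-\nabla_{S_0}U .
$$
Along an arbitrary path it follows that
$$
\frac d{ds}U(N-s,S(s),\eps)=-F+\log\det W-\tr(W\dot S)\le-F-\log\det\dot S-m,
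$$
because $\tr(W\dot S)\ge\log\det(W\dot S)+m$. We integrate and use $U(0,S,\eps)=-\tr S$.
\end{proof}

\section{The second moment and the proof of the main theorem}\label{sec:proof}

\begin{proposition}\label{moment}
Let $L$ be an $\cO$-stable lattice of rank $m$ and let $t>0$. Let $\psi:[0,\infty)\to(0,1]$ be a continuous decreasing function with limit $\psi_\infty$ at infinity. Assume that
$$
\Theta_L(tI+R)\le\Theta_L(t)\det\psi(R)\qquad\text{for all }R\in\cP .
$$
Then
$$
-\Theta_L'(t)/\Theta_L(t)\ge\pi am\,(1-\psi_\infty).
$$
\end{proposition}

\begin{proof}
We fix $\alpha>0$ with $m\alpha^{1/m}+m\alpha\le1$, and we fix $\kappa>0$. For large $N$ we put
$$
f(\eps)=U(N,e^{-N}I,\eps),\qquad r_0=e^{-N/2},\qquad r_1=e^{-(1-\alpha)N/2}.
$$
We shall compare the values of $f$ on the circles $|\eps|=r_0$ and $|\eps|=r_1$. All terms $o(1)$ refer to $N\to\infty$ and are uniform on these circles.

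\smallskip
\emph{Step 1: bounds for $F$.} Separating the terms with $x'=0$ in \eqref{P1}, we write
\begin{equation}\label{split}
e^{F(S,\eps)}=\frac{\Theta_L(tI+|\eps|^2S^{-1})+\rho}{\Theta_L(t)\det S},\qquad\rho\ge0 .
\end{equation}
Let $0<\eta<\min(1,t)$, $S\preceq\eta I$ and $|\eps|\le\eta$. Since $|x'+\eps x|^2\ge\frac12|x'|^2-\eta^2|x|^2$, we have
$$
\rho\le\Theta_L(t-\eta)\bigl(\Theta_L(1/(2\eta))-1\bigr).
$$
We fix $\eta$ so small that the right side is at most $\kappa$. A theta series is at least $1$, so the assumption on $\psi$ gives
\begin{equation}\label{local}
e^{F(S,\eps)}\le(1+\kappa)\det\bigl(S^{-1}\psi(|\eps|^2S^{-1})\bigr)\qquad(S\preceq\eta I,\ 0<|\eps|\le\eta).
\end{equation}
For arbitrary $S$ and $\eps$, the definition of $\cZ$ and Lemmas \ref{shape} and \ref{rough} give
\begin{equation}\label{global}
e^{F(S,\eps)}\le\Theta_{L^\vee}(S)\le\det\chi_0(S).
\end{equation}

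\smallskip
\emph{Step 2: the inner circle.} Let $|\eps|=r_0$ and consider the path $S(s)=e^{s-N}I$. By \eqref{split} and Jensen's inequality,
$$
F+\log\det\dot S\ge\log\frac{\Theta_L(t+e^{-s})}{\Theta_L(t)}\ge-e^{-s}\tr C_0 .
$$
The first claim of Proposition \ref{value} yields
\begin{equation}\label{inner}
f(\eps)\ge mN-\tr C_0-m\qquad(|\eps|=r_0).
\end{equation}

\smallskip
\emph{Step 3: the outer circle.} We claim that
\begin{equation}\label{outer}
f(\eps)\le mN\bigl(1-\alpha(1-\psi_\infty)+\kappa+o(1)\bigr)\qquad(|\eps|=r_1).
\end{equation}
Let $\lambda_1(s)\le\dots\le\lambda_m(s)$ be the eigenvalues of $S(s)$ along the trajectory which defines $f(\eps)$. By \eqref{apriori} they are increasing Lipschitz functions with values in $[e^{-N},N+1]$. Their right derivatives are the diagonal entries of $\dot S$ in a suitable orthonormal eigenbasis of $S$. Hadamard's inequality therefore gives $\det\dot S\le\prod\dot\lambda_i$. Since $1+\log x\le x$, the integrand of \eqref{action} is at most
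\begin{equation}\label{integrand}
m\Bigl(e^F\prod_i\dot\lambda_i\Bigr)^{1/m}.
\end{equation}

Let $s_1$ be the first time at which $\lambda_m=\eta$. If there is no such time, we put $s_1=N$. Write $\lambda_i(s_1)=e^{-(1-x_i)N}$, where $0\le x_1\le\dots\le x_m\le1$. By dominated convergence,
$$
\int_{e^{-N}}^{\lambda_i(s_1)}\psi\Bigl(\frac{r_1^2}\lambda\Bigr)\frac{d\lambda}\lambda
=N\int_0^{x_i}\psi(e^{(\alpha-x)N})\,dx\le N\bigl(l(x_i)+o(1)\bigr),
$$
where
$$
l(x)=x-(1-\psi_\infty)\min(x,\alpha).
$$
By \eqref{local} and H\"older's inequality, the integral of \eqref{integrand} over $[0,s_1]$ is at most
$$
N\Bigl(m\prod_il(x_i)^{1/m}+m\kappa+o(1)\Bigr).
$$
If $s_1=N$, this proves \eqref{outer}, because $l(x_i)\le l(1)=1-\alpha(1-\psi_\infty)$.

Assume that $s_1<N$. Then $x_m=1-o(1)$. By \eqref{global} and the inequality of means, \eqref{integrand} is at most $\sum\chi_0(\lambda_i)\dot\lambda_i$. Hence the interval $[s_1,N]$ and the term $-\tr S(N)$ together contribute at most
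$$
\sum_i\int_{\lambda_i(s_1)}^{N+1}(\chi_0(\lambda)-1)\,d\lambda=N\sum_i(1-x_i)+O(\sqrt N).
$$
It remains to estimate
$$
T=m\prod_il(x_i)^{1/m}+\sum_i(1-x_i).
$$
If $x_1\ge\alpha$, then $T\le\sum(l(x_i)+1-x_i)=m-m\alpha(1-\psi_\infty)$. If $x_1<\alpha$, then by the choice of $\alpha$
$$
T\le m\alpha^{1/m}+m-1+o(1)\le m-m\alpha+o(1).
$$
This proves \eqref{outer}.

\smallskip
\emph{Step 4: comparison of the circles.} By \eqref{laplace}, the Laplacian of $f$ satisfies $\Delta f\le4\tr C_0$ on the torus $\CC/\cO$. The torus has area $1/a$, and the integral of $\Delta f$ over it is zero. Thus the integral of $\Delta f$ over any disc of radius $r<1/2$ is at least $-4\tr C_0/a$. Let $\bar f(r)$ be the mean of $f$ on $|\eps|=r$. Green's formula gives $2\pi r\bar f'(r)\ge-4\tr C_0/a$, whence
$$
\bar f(r_0)-\bar f(r_1)\le\frac{2\tr C_0}{\pi a}\log\frac{r_1}{r_0}=\frac{\tr C_0}{\pi a}\,\alpha N .
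$$
We combine this with \eqref{inner} and \eqref{outer}, divide by $\alpha N$ and let $N\to\infty$. The result is
$$
\tr C_0\ge\pi am\,(1-\psi_\infty-\kappa/\alpha).
$$
The number $\alpha$ depends only on $m$, so we may let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We fix $m$ and a number $b$ with $1\le b<a$. Let $\delta$ be the supremum of
$$
\Theta_M(t)^{1/k}/\beta_b(t)
$$
over all $t>0$ and all $\cO$-stable lattices $M$ of rank $k\le m$. Suppose that $\delta>1$. By Lemma \ref{rough} the ratio is at most $\chi_0(t)/\beta_b(t)$, which tends to $1$ as $t\to0$ and as $t\to\infty$. By compactness, the supremum is attained at some $M$ of rank $k$ and some $t$. By \eqref{beta} and \eqref{duality} we may assume that $t\ge1$.

By Lemma \ref{betalemma}, we can apply Lemma \ref{shape}(1) with $\chi=\delta\beta_b$. For $R\in\cP$ it gives
$$
\Theta_M(tI+R)\le\delta^k\det\beta_b(tI+R)=\Theta_M(t)\det\psi(R),\qquad
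\psi(r)=\frac{\beta_b(t+r)}{\beta_b(t)}.
$$
Here $\psi_\infty=1/\beta_b(t)<1$. Proposition \ref{moment} shows that
$$
-\Theta_M'(t)/\Theta_M(t)\ge\pi ak\bigl(1-1/\beta_b(t)\bigr).
$$
But $t$ is a critical point of the ratio, so
$$
-\Theta_M'(t)/\Theta_M(t)=-k\beta_b'(t)/\beta_b(t)=\pi bk\bigl(1-1/\beta_b(t)\bigr).
$$
This contradicts $b<a$. Hence $\delta\le1$. Letting $b\to a$, we obtain \eqref{mainbound} for $\cO$-stable lattices. Lemma \ref{shape}(2) extends it to weakly $\cO$-stable lattices.
\end{proof}

\begin{remark}
The lattice $H^m$ has Gaussian mass at least $(1+6e^{-\pi at})^m$. Thus the exponent $\pi a$ in $\beta_a$ is optimal, and the constant $c=6.014\ldots$ is optimal within $0.25\%$. We expect that the factor $1.0004^m$ in \eqref{consequences} can be removed, but our argument does not prove this.
\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Short vectors}
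Let $L$ be weakly $\cO$-stable of rank $m$ and let $0<k\le m/8$. We choose $t\ge1$ with $ce^{-\pi at}=k/m$. Theorem \ref{main} gives
$$
\#\{x\in L:|x|^2\le ak\}\le e^{\pi akt}\Theta_L(t)\le\Bigl(\frac{6.015\,em}k\Bigr)^k .
$$
For integral $k$, the lattice $H^m$ has at least $6^k\binom mk$ such vectors. Letting $k$ and $m/k$ tend to infinity, we see that $6.015$ cannot be replaced by a number less than $6$.

\subsection{Epstein zeta functions}
Eisenberg, Regev and Stephens-Davidowitz \cite{ERS} proved that
$$
\sum_{x\in L\setminus\{0\}}(|x|^2+q)^{-s}\le\sum_{x\in\ZZ^n\setminus\{0\}}(|x|^2+q)^{-s}
$$
for weakly stable $L$, $s>n/2$ and $0\le q\le(2s-n)/(n+2)$. For Eisenstein lattices the inequality holds, and is strict, for all $q\ge0$. To see this, subtract $1$ from both sides of the first inequality in \eqref{consequences} and integrate against $t^{s-1}e^{-\pi qt}dt$.

\subsection{Unimodular and cyclotomic lattices}
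Bollauf and Lin \cite{BL} conjectured \eqref{tight} for integral unimodular lattices. Theorem \ref{main} proves their conjecture, in every rank $n$, for the lattices with a fixed-point-free automorphism of order three. It also gives the uniform gap
$$
\Theta_{\ZZ^n}(1)/\Theta_L(1)>1.008^n ,
$$
since $\Theta_{\ZZ^2}(1)>1.18$ and $\beta_a(1)<1.16$. The theorem applies as well to every weakly stable module lattice over a cyclotomic ring whose conductor is divisible by $3$, when the roots of unity act by isometries.

\subsection{Theta series of genus two}
Shi, Dai and Sol\'e \cite{SDS} proposed an extension of \eqref{tight} to Siegel theta series. It amounts to the inequality $\Theta_{L\otimes M}\le\Theta_{\ZZ^n\otimes M}$ for all Euclidean lattices $M$, and they proved it when $L$ comes from a binary self-dual code. For the hexagonal lattice and an \emph{arbitrary} weakly stable $L\subset\RR^n$ we obtain
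\begin{equation}\label{genus2}
\Theta_{L\otimes H}(t)\le1.0004^n\,\Theta_{\ZZ^n\otimes H}(t)\qquad(t>0).
\end{equation}
Indeed, $L\otimes H=\sqrt a\,(L+\omega L)$ is an Eisenstein lattice of rank $n$. By uniqueness, the first member of its canonical filtration is invariant under complex conjugation. Its span is therefore the complexification of a real subspace $V$, and it equals $(L\cap V)\otimes H$. This submodule has covolume $\vol(L\cap V)^2\ge1$, and it has the least slope among all submodules. Thus $L\otimes H$ is weakly $\cO$-stable, and \eqref{genus2} follows from Theorem \ref{main}.

\end{document}
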